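\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fac}[theorem]{Fact}
\newtheorem{thmx}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[Box rank and stable regularity]{Box rank and a characterization of stable regularity for hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$, we determine which hereditarily closed families of $k$-partite $k$-hypergraphs satisfy the stable regularity lemma. They are the families on which a certain rank is bounded or, equivalently, which omit an explicit tree configuration. The same configuration characterizes the hereditary properties of $3$-graphs admitting zero $\mathrm{vdisc}_3$-error, which solves a problem of Terry and Wolf. We answer a question of Chernikov and Towsner by separating stable regularity from strong stable regularity, and show that the two agree once the exceptional set is measured against the whole vertex set. Finally, for fixed $k\geq3$, the optimal number of parts for hypergraphs of rank $d$ lies at level $\Theta(d)$ of the Ackermann hierarchy.
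\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stable regularity beyond graphs}
The study of tame hypergraph regularity seeks to match improved regularity lemmas with dividing lines from model theory. Its model result is due to Malliaris and Shelah \cite{MS}: a graph without large half-graphs has a bounded partition in which \emph{every} pair of parts has density close to $0$ or $1$. Large half-graphs have no such partition, so for hereditary families of graphs this property is equivalent to stability.

For hypergraphs there are two evident generalizations of stability. One can forbid large half-graphs between one coordinate and all the others (\emph{partition-wise} stability), or only in the graphs obtained by fixing all but two coordinates (\emph{slice-wise} stability). For hereditary families of $3$-hypergraphs, Chernikov and Towsner \cite{CT} arrived at the following picture:
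\begin{gather*}
\text{partition-wise stable}\Rightarrow\text{strong stable regularity}\\
\Rightarrow\text{stable regularity}\Rightarrow\text{slice-wise stable}.
\end{gather*}
The first and last implications are strict. They asked whether the middle one is strict, and whether stable or strong stable regularity has a combinatorial characterization. Here we characterize stable regularity in every arity, and show that the middle implication is strict.

\subsection{History of the problem}
Stable regularity for partition-wise stable hypergraphs is due to Chernikov and Starchenko \cite{CS} and to Ackerman, Freer and Patel \cite{AFP}. Strong forms of the graph lemma appear in \cite{TW,CCP}. Terry and Wolf \cite{TW} studied partitions of $3$-graphs with no irregular triples, under the name of zero $\mathrm{vdisc}_3$-error. They showed that partition-wise stability is not necessary, conjectured that slice-wise stability is sufficient, and asked for a characterization (Problem 2.14(1), in the numbering used in \cite{CT}).

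The closest results to ours are two theorems of \cite{CT} about $3$-hypergraphs. In \cite[Section 8]{CT}, partition-wise stability in one direction together with slice-wise stability in the opposite one is shown to imply strong stable regularity. In \cite[Section 7.2]{CT}, a slice-wise stable relation on the branches of a ternary tree is shown to fail stable regularity. Later Chernikov and Towsner \cite{CT2} showed that a related property, involving partitions of pairs, cannot be described by a single family of excluded hypergraphs.

If a small fraction of the tuples of parts may be exceptional, the bounds are well understood. Slice-wise bounded VC-dimension then gives $2^{\mathrm{poly}(1/\eps)}$ parts \cite{GSW}, and the only growth rates of weak regular partitions in hereditary properties are constant, polynomial, exponential and tower \cite{ST}. Ackermann-type bounds are known for the full hypergraph regularity lemma, where the level grows with the arity \cite{MoS}.

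\subsection{Summary of the results}
Until Section \ref{sec:TW}, a \emph{hypergraph} is a tuple $H=(E;X_1,\dots,X_k)$ with $E\subseteq X:=\prod_iX_i$ and with finite non-empty \emph{sides} $X_i$. We put $E^1:=E$ and $E^0:=X\setminus E$. A family is \emph{hereditarily closed} if it is closed under isomorphism and under passing to non-empty subsets of the sides.

A \emph{box} is a set $B=\prod_iB_i$ with $B_i\subseteq X_i$. We write $B[i\to S]$ for the box obtained by replacing $B_i$ with $S$. A non-empty box is \emph{$\eps$-homogeneous} if the density of $E$ on it lies in $[0,\eps)\cup(1-\eps,1]$. An \emph{$\eps$-homogeneous partition of size $N$} consists of partitions of the sides into at most $N$ parts each, such that all products of parts are $\eps$-homogeneous.

\begin{definition}\label{def:reg}
A family $\cH$ of hypergraphs satisfies:
\begin{enumerate}
\item \emph{stable regularity} if for each $\eps>0$ there is $N$ such that all members have $\eps$-homogeneous partitions of size $N$;
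\item \emph{semi-strong stable regularity} if for all $\eps>0$ and $f:\mathbb N\to(0,1]$ there is $N$ with the following property. Each member has, for some $N'\leq N$, partitions $X_i=\bigsqcup_{0\leq t<N'}A_{i,t}$ (empty parts allowed) such that $|A_{i,0}|\leq\eps|X_i|$ and all non-empty boxes $\prod_iA_{i,t_i}$ with $t_1,\dots,t_k\geq1$ are $f(N')$-homogeneous;
\item \emph{strong stable regularity} if the same holds with $|A_{i,0}|\leq\eps|A_{i,1}|$.
\end{enumerate}
\end{definition}

Items (1) and (3) are the notions of \cite{CT}. The normalization of the \emph{exceptional} parts $A_{i,0}$ in (2) is the one used in \cite{CT2}. Our characterization uses a rank modeled on Shelah's $2$-rank.

\begin{definition}\label{def:rank}
Every non-empty box $B$ has $\rk(B)\geq0$. We declare $\rk(B)\geq d+1$ if for both $e=0$ and $e=1$ there is a non-empty box $A\subseteq B\cap E^e$ such that
\[\rk\big(B[i\to A_i]\big)\geq d\quad\text{for every }i\in[k].\]
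The \emph{box rank} $\rk(H)$ is the largest $d$ with $\rk(X)\geq d$.
\end{definition}

We also give a counterpart of the perfect regularity of \cite{CT}, in which countable partitions may be iterated finitely many times.

\begin{definition}\label{def:depth}
Consider an ultraproduct of hypergraphs with its Loeb measures. A measurable box $B$ has \emph{depth $0$} if $B\cap E^0$ or $B\cap E^1$ is null. It has \emph{depth at most $r+1$} if, for some $i$, there is a countable measurable partition $B_i=\bigsqcup_nS_n$ with every $B[i\to S_n]$ of depth at most $r$.
\end{definition}

\begin{thmx}\label{thm:main}
For each $k\geq2$ there is $\eps_k>0$ such that the following are equivalent for every hereditarily closed family $\cH$ of $k$-partite $k$-hypergraphs.
\begin{enumerate}
\item $\cH$ satisfies stable regularity.
\item The members of $\cH$ have $\eps_k$-homogeneous partitions of bounded size.
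\item The box rank is bounded on $\cH$.
\item $\cH$ satisfies semi-strong stable regularity.
\item In every ultraproduct of members of $\cH$, the full box has finite depth.
\end{enumerate}
\end{thmx}

Having rank at least $d$ amounts to containing one explicit configuration, a \emph{box tree} of height $d$ (Definition \ref{def:tree}). The problem of Terry and Wolf concerns non-partite $3$-graphs and equipartitions, and tests only triples of distinct parts. This requires an additional argument, but the obstruction is the same.

\begin{thmx}\label{thm:TW}
A hereditary property of $3$-graphs admits zero $\mathrm{vdisc}_3$-error if and only if, for some $d$, none of its members contains a box tree of height $d$ with all vertices distinct.
\end{thmx}

The next result answers the problem posed at the end of \cite[Section 4]{CT}. By Theorem \ref{thm:main}, the separation is caused entirely by the normalization of the exceptional parts. We do not characterize the smaller class given by Definition \ref{def:reg}(3).

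\begin{thmx}\label{thm:sep}
Some hereditarily closed family of $3$-partite $3$-hypergraphs satisfies stable regularity and fails strong stable regularity.
\end{thmx}

Finally, let $N_{k,d}(\eps)$ be the least $N$ such that every $k$-partite $k$-hypergraph of rank less than $d$ has an $\eps$-homogeneous partition of size $N$. Put $F_0(n):=n+1$, and let $F_{r+1}(n):=F_r^{(n)}(n)$ be given by $n$-fold iteration. Thus $F_2$ is exponential and $F_3$ is of tower type.

\begin{thmx}\label{thm:bounds}
Let $k\geq3$ and $d\geq13$. For all sufficiently small $\eps>0$,
\[F_{\lfloor(d-7)/3\rfloor}(\lceil1/\eps\rceil)\leq N_{k,d}(\eps)\leq F_{2kd+3}(\lceil1/\eps\rceil).\]
\end{thmx}

So a hereditarily closed family satisfying stable regularity always does so with a primitive recursive bound, but already for $k=3$ the bound can outgrow any prescribed primitive recursive function. For stable graphs it is polynomial \cite{MS}.

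\subsection{Choice of a setting and structure of the paper}
Since we want bounds, we work mostly with finite hypergraphs. For ultraproducts we use only \L o\'s's theorem, Fubini, and approximation by internal sets; see \cite[Section 2]{CT}.

Section \ref{sec:trees} introduces box trees. Section \ref{sec:upper} constructs partitions by building a box tree through successive substitutions. The count of substitutions goes back to Alon, Pach and Solymosi \cite{APS}. Coregliano and Malliaris \cite{CM1,CM2} used substitutions and recursive blow-ups to study homogeneous sets of positive measure in limit objects. We combine this idea with the usual search for a gap between scales, as in \cite{AFKS}.

Section \ref{sec:lower} proves the converse and completes Theorem \ref{thm:main}. From \cite[Section 7.2]{CT} we take the idea of examining a part that splits at the coarsest scale. We apply it to a non-uniform measure on the tree. Sections \ref{sec:TW}, \ref{sec:sep} and \ref{sec:ack} prove Theorems \ref{thm:TW}, \ref{thm:sep} and \ref{thm:bounds}. The last construction uses quasirandom choices along a sequence of refining partitions, in the spirit of Gowers \cite{G}.

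\section{Box rank, box trees and substitutions}\label{sec:trees}

\subsection{Some notation}
Let $\Sigma:=\{0,1\}\times[k]$. For words $u,v$ over $\Sigma$, we write $uv$ for their concatenation, $u\sqsubseteq v$ if $u$ is a prefix of $v$, and $u\wedge v$ for their longest common prefix. Elements of $\Sigma^d$ are the \emph{leaves} of $\Sigma^{\leq d}$. The \emph{value} of a tuple is the $e$ for which it lies in $E^e$. Normalized counting measures and Loeb measures are denoted by $\mu$.

\subsection{Box trees}
\begin{definition}\label{def:tree}
A \emph{box tree of height $d$} consists of maps $x_i:\Sigma^d\to X_i$, $i\in[k]$, not necessarily injective, such that for all $v\in\Sigma^{<d}$ and $e\in\{0,1\}$,
\[\big(x_1(s_1),\dots,x_k(s_k)\big)\in E^e\quad\text{whenever }s_i\sqsupseteq v(e,i)\text{ for all }i\in[k].\]
\end{definition}

\begin{lemma}\label{lem:tree}
We have $\rk(B)\geq d$ if and only if there is a box tree of height $d$ with each $x_i$ taking values in $B_i$.
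\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Given a tree of height $d+1$ in $B$, let $A^e_i$ be the image under $x_i$ of the leaves starting with $(e,i)$. Then $\prod_iA^e_i\subseteq B\cap E^e$, and the subtree above $(e,i)$ lies in $B[i\to A^e_i]$. Conversely, given boxes $A^0,A^1$ as in Definition \ref{def:rank}, place a tree of height $d$ from $B[i\to A_i^e]$ above each letter $(e,i)$.
\end{proof}

A \emph{slice} of a hypergraph is obtained by fixing some of the coordinates. By induction from Definition \ref{def:rank}, adding or deleting a one-element side does not change the rank. For $k=1$ the rank is at most $1$.

\begin{example}
Half-graphs have unbounded rank. Indeed, order $\Sigma$ so that $(1,1)<(1,2)$ and $(0,2)<(0,1)$; the identity maps then form a box tree for the lexicographic order on $\Sigma^d$. The counterexample of \cite[Section 7.2]{CT} relates three ternary words if they have three different digits at their first disagreement. It also has unbounded rank: encode the letters $(1,i)$ by $00,01,02$ and the letters $(0,i)$ by $10,11,20$.
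\end{example}

\subsection{Patterns and substitutions}
A \emph{pattern} $P$ has finitely many vertices, each assigned a side in $[k]$, with every side used. It also has a set of \emph{constraints}, each prescribing a value for a $k$-tuple of vertices with one vertex from each side. A \emph{copy} of $P$ in a box $B$ is a map sending the vertices of side $i$ into $B_i$, for all $i$, and obeying the constraints. Let $t(P,B)$ be the measure of the set of copies. We do not normalize by the size of $B$, so $t(P,B)$ is monotone in $B$.

Let $v$ be a vertex of $P$ on side $i$. The \emph{substitution} $P[v\to Q]$ replaces $v$ by a disjoint copy of the pattern $Q$, and imposes each constraint that involved $v$ on every vertex of $Q$ of side $i$.

Let $T_0$ have one vertex on each side and no constraints. Let $D$ have vertex set $\Sigma$, with $(e,i)$ on side $i$ and with $((e,1),\dots,(e,k))$ required to have value $e$, for $e=0,1$. Obtain $T_{h+1}$ by substituting $T_h$ for each of the $2k$ vertices of $D$ in turn. The copies of $T_d$ are exactly the box trees of height $d$. For $d\geq1$, listing the intermediate steps gives patterns
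\begin{equation}\label{eq:list}
P_{-1}=T_0,\quad P_0=D,\quad P_1,\ \dots,\ P_L=T_d,\qquad L:=2kd,
\end{equation}
where each $P_J$ with $J\geq1$ has the form $P_a[v\to P_b]$ with $a,b<J$. Since $t(T_0,B)=\mu(B)$ and $t(D,B)=\mu(B\cap E^0)\mu(B\cap E^1)$, we have
\begin{equation}\label{eq:base}
\min_e\mu(B\cap E^e)\leq t(P_J,B)^{1/2}\qquad(J=-1,0).
\end{equation}

\section{The regularity lemma for hypergraphs of bounded box rank}\label{sec:upper}

\subsection{Undoing one substitution}
The following holds both in finite hypergraphs and in their ultraproducts.

\begin{lemma}\label{lem:split}
Suppose that $t(P[v\to Q],B)\leq\rho^2$, where $\rho\geq0$ and $v$ is on side $i$. Call a measurable set $S\subseteq B_i$ \emph{thin} if $t(Q,B[i\to S])\leq\rho$. If all thin subsets of a measurable set $R\subseteq B_i$ have measure at most $u$, then $t(P,B[i\to R])\leq u+\rho$.
\end{lemma}
\begin{proof}
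Let $y$ range over the placements in $B$ of the vertices of $P$ other than $v$. Let $A(y)$ be the set of elements of $B_i$ completing $y$ to a copy of $P$. By Fubini,
\[t(P[v\to Q],B)=\int t\big(Q,B[i\to A(y)]\big)\,d\mu(y).\]
So $A(y)$ is thin outside a set of $y$ of measure at most $\rho$. Subsets of thin sets are thin, and therefore
\[t(P,B[i\to R])\leq\int\mu(A(y)\cap R)\,d\mu(y)\leq u+\rho.\qedhere\]
\end{proof}

\subsection{Perfect decompositions}
\begin{prop}\label{prop:depth}
In Theorem \ref{thm:main}, (3) implies (5) and (5) implies (4). If all ranks are less than $d$, the depth in (5) is at most $2kd$.
\end{prop}
\begin{proof}
We show by induction that $t(P_J,B)=0$ implies that $B$ has depth at most $\max(J,0)$. For $J\leq0$ use \eqref{eq:base}. For $P_J=P_a[v\to P_b]$, apply Lemma \ref{lem:split} with $\rho=0$. Take a maximal disjoint family of thin sets $S_n$ of positive measure; it is countable. Let $R$ be the rest of $B_i$. Then $t(P_b,B[i\to S_n])=0$ and $t(P_a,B[i\to R])=0$, so the inductive hypothesis applies to all these boxes. By \L o\'s, an ultraproduct of hypergraphs of rank less than $d$ contains no copy of $P_L$. This gives (5).

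Now assume (5), and suppose that (4) fails for $\eps,f$. Take a non-principal ultraproduct of witnesses for $N=1,2,\dots$. For a box $B$ of finite depth and $\delta>0$, there are sets $W_i$ of measure at most $\delta$ such that finitely many boxes of depth $0$ cover $B\cap\prod_i(X_i\setminus W_i)$. This follows by induction on the depth: keep finitely many of the $S_n$, losing measure at most $\delta/2$, and share the remaining $\delta/2$ among them.

Apply this to the full box with $\delta=\eps/2$. Partition $X_i\setminus W_i$ into the atoms generated by the sides of the covering boxes, and add null atoms to $W_i$. All products of the remaining atoms have density exactly $0$ or $1$. Let $N'$ bound the number of parts. Sufficiently close internal partitions have exceptional parts of measure less than $\eps$, and their other products are $f(N')$-homogeneous. By \L o\'s this contradicts the choice of the witnesses.
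\end{proof}

\subsection{A finitary version with bounds}
\begin{prop}\label{prop:finite}
For all $k,d,\eps,f$ there is $N$ such that every hypergraph with $t(T_d,X)\leq1/N$ has partitions as in Definition \ref{def:reg}(2) with $N'\leq N$.
\end{prop}
\begin{proof}
Use the list \eqref{eq:list}, and let $q:=\lceil(L+1)/\eps\rceil$. Choose integers $g_0(n)\geq n$ with
\begin{equation}\label{eq:g0}
(2^nq)^kg_0(n)^{-1/2}<f(2^n+1).
\end{equation}
Given $g_{J-1}$ and $n\geq1$, define
\begin{equation}\label{eq:rec}
a_0:=1,\qquad a_{l+1}:=2g_{J-1}\big(n(a_l+1)\big),\qquad g_J(n):=a_{nq}^2.
\end{equation}
The $a_l$ increase, and $g_J(n)\geq n$. Put $N:=2^{g_L(1)}+1$.

For $J=L,\dots,0$ we construct an integer $n_J$ with $g_J(n_J)\leq g_L(1)$, sets $W_i\subseteq X_i$ of measure at most $(L-J)/q$, and at most $n_J$ boxes covering $\prod_i(X_i\setminus W_i)$, such that each of these boxes satisfies
\[t(P_j,B)\leq1/g_J(n_J)\quad\text{for some }j\leq J.\]
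We start with $n_L=1$ and the box $X$.

Suppose stage $J\geq1$ is given. Write $n=n_J$, take the $a_l$ from \eqref{eq:rec}, and put $\rho:=1/a_{nq}$. Boxes with $j<J$ are kept. For every other box $B$, Lemma \ref{lem:split} applies to $P_J=P[v\to Q]$, with $v$ on side $i$, say. Choose $S^B_1,S^B_2,\ldots\subseteq B_i$ successively, each a largest thin set disjoint from its predecessors (possibly empty). Their measures do not increase, so $\mu(S^B_p)\leq1/p$. Hence $R^B_p:=B_i\setminus(S_1^B\cup\dots\cup S^B_p)$ satisfies
\[t(P,B[i\to R^B_p])\leq1/p+\rho.\]
As $\sum_B\sum_p\mu(S_p^B)\leq n$, there is $l<nq$ with
\[\sum_B\ \sum_{a_l<p\leq a_{l+1}}\mu(S^B_p)\leq1/q.\]
Add the sets in this sum to $W_i$. Replace $B$ by the boxes $B[i\to S_p^B]$, $p\leq a_l$, and $B[i\to R^B_{a_{l+1}}]$. There are now at most $n_{J-1}:=n(a_l+1)$ boxes. Each has $t(P_j,\cdot)\leq2/a_{l+1}=1/g_{J-1}(n_{J-1})$ for some $j<J$. Also $g_{J-1}(n_{J-1})\leq a_{l+1}\leq g_J(n)$. This completes stage $J-1$.

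At stage $0$ let $n=n_0\leq g_L(1)$. The sides of the boxes cut $X_i\setminus W_i$ into at most $2^n$ atoms. Add those of measure less than $1/(2^nq)$ to $W_i$, so that $\mu(W_i)\leq(L+1)/q\leq\eps$. A product of remaining atoms has measure at least $(2^nq)^{-k}$ and lies in one of the boxes. By \eqref{eq:base} and \eqref{eq:g0}, it is $f(N')$-homogeneous for $N':=2^n+1$.
\end{proof}

Removing the exceptional parts takes some care when a side is small.

\begin{lemma}\label{lem:absorb}
Semi-strong stable regularity implies stable regularity.
\end{lemma}
\begin{proof}
Let $N(\delta)$ be the bound in Definition \ref{def:reg}(2) for $\delta$ and the constant function $f=\delta$. Given $\eps<1$, put
\[\delta_0:=\eps/(6k),\qquad M_j:=N(\delta_j)/\delta_j,\qquad\delta_{j+1}:=1/(2M_j),\qquad M_{-1}:=0.\]
For a given member of the family, choose $j\in\{0,\dots,k\}$ such that no side has size in $(M_{j-1},M_j]$, and take the partitions for $\delta:=\delta_j$. Sides of size at most $M_{j-1}$ have empty exceptional parts. On any other side, the non-exceptional parts $A$ satisfy
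\[\sum_A\lfloor3\delta|A|\rfloor\geq3\delta(1-\delta)|X_i|-N(\delta)\geq\delta|X_i|.\]
So we can distribute the exceptional vertices, giving at most $3\delta|A|$ of them to $A$. All resulting boxes are $(3k+1)\delta$-homogeneous, hence $\eps$-homogeneous.
\end{proof}

\begin{remark}\label{rem:level}
This proves the upper bound in Theorem \ref{thm:bounds}. Say that a function has \emph{level $r$} if it is bounded by a fixed iterate of $F_r$ applied to its largest argument. For $r\geq2$ such functions are closed under composition, and iterating one of them a polynomial number of times gives level $r+1$. For $f=\eps$ we may take $g_0(n)=(2^nq)^{2k+2}$, which has level $2$ in $n,q$. By \eqref{eq:rec}, $g_L$ has level $L+2$. Lemma \ref{lem:absorb} adds a bounded number of compositions. Finally, a fixed iterate of $F_{L+2}$ is eventually below $F_{L+3}$.
\end{remark}

\section{Unbounded box rank and the failure of stable regularity}\label{sec:lower}

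\subsection{Making a box tree uniform}
An \emph{embedding} $\varphi:\Sigma^{\leq h}\to\Sigma^{\leq n}$ is a map with $\varphi(va)\sqsupseteq\varphi(v)a$ for all $v\in\Sigma^{<h}$ and $a\in\Sigma$. We need a case of Deuber's Ramsey theorem for regular trees \cite{D}; see also \cite[Section 4]{S}.

\begin{fac}\label{fac:Deuber}
For all $d,c$ there is $n$ with the following property. For every $c$-coloring of the embeddings $\Sigma^{\leq2}\to\Sigma^{\leq n}$, there is an embedding $\psi:\Sigma^{\leq d}\to\Sigma^{\leq n}$ such that $\psi\circ\varphi$ has the same color for all embeddings $\varphi:\Sigma^{\leq2}\to\Sigma^{\leq d}$.
\end{fac}

\begin{lemma}\label{lem:tidy}
Suppose that the rank is unbounded on $\cH$ but bounded on the $(k-1)$-ary slices of its members. Then members of $\cH$ contain arbitrarily high box trees with the following properties, for each $i\in[k]$.
\begin{enumerate}
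\item For every leaf $s$ and word $u\not\sqsubseteq s$, all tuples of the following form have the same value. The $i$th entry is $x_i(s)$, and the others are $x_j(s_j)$, where for some $v\sqsupseteq u$ and some $e\in\{0,1\}$ we have $s_j\sqsupseteq v(e,j)$ for all $j\neq i$.
\item The map $x_i$ is injective on the leaves ending in $(0,i)(1,i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a very high box tree, and extend the $x_i$ to all words by choosing a leaf above each word. Color an embedding $\varphi$ of $\Sigma^{\leq2}$ by the values of all tuples $(x_j(\varphi(s_j)))_{j\in[k]}$ with $s_j\in\Sigma^2$. Compose the $x_i$ with the map $\psi$ from Fact \ref{fac:Deuber}. This gives a box tree of any desired height $d$ in which all embeddings of $\Sigma^{\leq2}$ have the same color.

Consider a tuple as in (1). Put $w:=s\wedge u$, with $s\sqsupseteq wa$ and $u\sqsupseteq wb$ for letters $a\neq b$. Write $s=s^-a'$ with $a'\in\Sigma$. Since $|w|<|v|<d$, we have $s^-\sqsupseteq wa$. Thus there is an embedding with
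\[\varphi(\emptyset)=w,\quad\varphi(a)=s^-,\quad\varphi(aa')=s,\quad\varphi(b)=v,\quad\varphi(b(e,j))=s_j\ \ (j\neq i).\]
So the value of the tuple depends only on $(i,a,b,a',e)$.

Suppose that it depends on $e$ for some $(i,a,b,a')$. Fix a leaf $s$ starting with $a$ and ending with $a'$. The leaves above $b$ then give a box tree of height $d-1$ in the slice at $x_i(s)$, after exchanging $0$ and $1$ in the letters if necessary. For large $d$ this is impossible. As $a,b,a'$ depend only on $s$ and $u$, we obtain (1).

For (2), let $s=u(0,i)(1,i)$. The vertex $x_i(s)$ gives value $0$ when $(v,e)=(u,0)$, and value $1$ when $(v,e)=(u(0,i),1)$. Any other leaf $s'$ with the same ending has $u\not\sqsubseteq s'$. By (1), $x_i(s')$ gives equal values in the two cases, so $x_i(s')\neq x_i(s)$.
\end{proof}

\subsection{A system of intervals}\label{sec:intervals}
We write $|S|$ for the Lebesgue measure of $S\subseteq\mathbb R$. Put
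\[m:=2k,\qquad\kappa:=\frac{2^{-m-1}}m,\qquad\theta_0:=\frac{\kappa}{108km^2},\qquad\eps_k:=\Big(\frac{\kappa\theta_0}{10}\Big)^k.\]
We recursively define two kinds of intervals, \emph{cells} and \emph{forks}. The interval $[0,1)$ is a cell. For a cell $C=[p,p+h)$ and $n\geq0$, let
\[C_n:=\big[p,\,p+(1-2^{-n})h\big).\]
The interval $C_1$ is a cell. For $n\geq2$, we cut $C_n\setminus C_{n-1}$ into $m-1$ equal intervals and declare them to be cells. For $n\geq2$ the interval $C_n$ is a fork, whose \emph{children} are these $m-1$ cells and $C_{n-1}$.

We label the children of each fork $v$ bijectively as $v^a$, $a\in\Sigma$, by the same rule in every cell. We require the label of $C_{n-1}$ in $C_n$ to run through $\Sigma$ with period $m$, beginning with $C_1=C_2^{(0,1)}$ and $C_2=C_3^{(1,1)}$.

Two cells are nested or disjoint. Two distinct forks are disjoint, or one lies in a child of the other. Only finitely many cells exceed any given positive length.

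For a cell $C$ and $n\geq1$, the \emph{window} $I(C,n)$ is the interval $C\setminus C_{n-1}$, considered together with the pair $(C,n)$. \emph{Its forks} are $C_{n+1},\dots,C_{n+m}$. By construction:
\begin{enumerate}[(W1)]
\item for every $a\in\Sigma$, one of its forks $v$ has $v^a\supseteq C_n$;
\item every child of each of its forks meets $I(C,n)$ in an interval of length at least $\kappa|I(C,n)|$.
\end{enumerate}
Given $\theta>0$, call $I(C,n)$ \emph{critical} for a set $A$ of positive measure if
\[|A\cap C_n|\geq\theta|A|\quad\text{and}\quad|A\setminus C_{n+m}|\geq\theta|A|.\]

\begin{lemma}\label{lem:pieces}
Let $0<\theta\leq\theta_0$. Suppose we are given $k$ partitions of $[0,1)$, each into at most $N$ measurable sets. Then there are a set $W$, a point $x\in[0,1)$, a window $I$, and for each $j\in[k]$ a finite family of \emph{$j$-pieces}, with the following properties.
\begin{enumerate}
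\item The $j$-pieces are disjoint and cover $[0,1)\setminus W$. Each has the form $A\cap I'$, where $A$ is a part of the $j$th partition, $I'$ is a window critical for $A$, and $|A\cap I'|\geq\theta|A|\geq\theta^2/N$.
\item $I$ is the window of some piece, and $\dist(x,I)\leq|I|$.
\item Let $I^*$ be an interval with $|I^*|\geq|I|$ and $\dist(x,I^*)\leq|I^*|$. Then $|W\cap I^*|\leq54km^2\theta|I^*|\leq\kappa|I^*|/2$. For each $j$, the $j$-pieces meeting $I^*$ have total measure at most $5|I^*|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a part $A$ with $|A|\geq\theta/N$, and let $\nu$ be the normalized Lebesgue measure on $A$. Call a cell \emph{big} if its $\nu$-measure exceeds $1-\theta$. Suppose that $C$ is not big and $\nu(C)>\theta$. For the least $n$ with $\nu(C_n)\geq\theta$, the window $I(C,n)$ is critical and covers $C$ up to $\nu$-measure $\theta$.

The big cells form a finite non-empty chain. Let $C$ be the smallest, and let $n$ be least with $\nu(C_n)\geq\theta$. If $I(C,n)$ is critical, it covers $A$ up to $\nu$-measure $2\theta$. Otherwise $\nu(C_{n+m}\setminus C_{n-1})>1-2\theta$. This set is a disjoint union of at most $m^2$ cells, none of them big, and we apply the previous paragraph to each.

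In either case, at most $m^2$ disjoint critical windows cover $A$ up to $\nu$-measure $(m^2+2)\theta$. Discard those of $\nu$-measure less than $\theta$. The intersections of the others with $A$ are the pieces. Let $W$ consist of the points which, for some $j$, lie in no $j$-piece. Counting also the parts of measure less than $\theta/N$, we get
\[|W|\leq k(2m^2+3)\theta\leq\eta:=3km^2\theta<1/2.\]

By the Hardy--Littlewood maximal inequality, the points lying in a closed interval $J$ with $|W\cap J|>6\eta|J|$ form a set of measure at most $1/2$. Choose $x\in[0,1)$ outside this set and outside $W$. Then $x$ lies in a piece. Among the windows of pieces satisfying $\dist(x,I)\leq|I|$, let $I$ be a longest one.

Let $I^*$ be as in (3). Its closed threefold dilation contains $x$, so $|W\cap I^*|\leq18\eta|I^*|$. Suppose that the window $I'$ of a piece meets $I^*$. If $|I'|\geq2|I^*|$, then $\dist(x,I')\leq2|I^*|\leq|I'|$, contrary to the choice of $I$. So $I'$ lies in the fivefold dilation of $I^*$, which proves (3).
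\end{proof}

\subsection{Placing the intervals in a box tree}
Let $\cV$ be a finite set of forks. Choose $K$ so that all endpoints of their children are multiples of $1/K$. We call the intervals $[l/K,(l+1)/K)$, $0\leq l<K$, \emph{grid intervals}.

\begin{lemma}\label{lem:words}
There are words $\hat v$ for $v\in\cV$, and $\hat p$ for the grid intervals $p$, such that:
\begin{enumerate}
\item if a grid interval or a member of $\cV$ is contained in $v^a$, its word extends $\hat va$;
\item if $p\cap v=\emptyset$, then $\hat p$ and $\hat v$ are incomparable.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the region $[0,1)$ and the empty prefix. Given a region and its prefix, let $v_1,\dots,v_l$ be the maximal members of $\cV$ contained in the region. Choose $l+1$ incomparable extensions of the prefix. Assign the first $l$ to $v_1,\dots,v_l$, and the last to all grid intervals of the region outside $\bigcup_jv_j$. Continue in each region $v_j^a$ with prefix $\hat v_ja$.
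\end{proof}

\begin{prop}\label{prop:lower}
In Theorem \ref{thm:main}, (2) implies (3).
\end{prop}
\begin{proof}
Suppose that (2) holds with bound $N$ and that the rank is unbounded. Choose a minimal set of coordinates such that the slices on these coordinates have unbounded rank. It has at least two elements. These slices form a hereditarily closed family, and they belong to $\cH$ once one-element sides are added. Since $\eps_k$ decreases with $k$, we may pass to this family and assume that Lemma \ref{lem:tidy} applies.

Let $\theta:=\theta_0$, and let $\cV$ consist of the forks of all windows of length at least $\theta^2/N$. Take the words from Lemma \ref{lem:words} and a sufficiently high tree from Lemma \ref{lem:tidy}. For $i\in[k]$ and grid intervals $p$, choose distinct leaves $s(i,p)\sqsupseteq\hat p$ ending in $(0,i)(1,i)$. The vertices $x_i(s(i,p))$ induce a member of $\cH$ with exactly $K$ vertices on each side. Identifying each vertex with its grid interval, we regard $E$ as a subset of $[0,1)^k$. It has two properties.
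\begin{enumerate}[(a)]
\item $\prod_jv^{(e,j)}\subseteq E^e$ for all $v\in\cV$ and $e\in\{0,1\}$.
\item Let $u\in\cV$, $i\in[k]$ and $y_i\notin u$. Then there is $c=c(u,i,y_i)$ such that $(y_1,\dots,y_k)\in E^c$ whenever $y_j\in v^{(e,j)}$ for all $j\neq i$, for some $e$ and some $v\subseteq u$ in $\cV$.
\end{enumerate}

Apply Lemma \ref{lem:pieces} to an $\eps_k$-homogeneous partition of size $N$. The window $I=I(C,n)$ is critical for a part $A_i$ on some side $i$, and its forks belong to $\cV$. Let $u:=C_{n+m}$. There is a set $A'\subseteq A_i\setminus u$ with $|A'|\geq\theta|A_i|/2$ on which $c(u,i,\cdot)$ has a constant value $c$. Put $e:=1-c$. By (W1), some fork $v\subseteq u$ of $I$ has $v^{(e,i)}\supseteq C_n$, so $|A_i\cap v^{(e,i)}|\geq\theta|A_i|$.

Let $j\neq i$. By (W2) and Lemma \ref{lem:pieces}(3), the $j$-pieces meeting $I$ cover measure at least $\kappa|I|/2$ of $v^{(e,j)}$, and their total measure is at most $5|I|$. One of them therefore has at least a $\kappa/10$ fraction of its measure in $v^{(e,j)}$. The part $A_j$ containing it satisfies $|A_j\cap v^{(e,j)}|\geq\kappa\theta|A_j|/10$.

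By (a), the box $B:=\prod_j(A_j\cap v^{(e,j)})$ lies in $E^e$. By (b), the box $B[i\to A']$ lies in $E^{1-e}$. Each fills at least an $\eps_k$ fraction of $\prod_jA_j$, contradicting homogeneity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (1)$\Rightarrow$(2) is trivial, and (2)$\Rightarrow$(3) is Proposition \ref{prop:lower}. Proposition \ref{prop:depth} gives (3)$\Rightarrow$(5)$\Rightarrow$(4), and Lemma \ref{lem:absorb} gives (4)$\Rightarrow$(1).
\end{proof}

\section{Hereditary properties of $3$-graphs with no irregular triples}\label{sec:TW}

We view a $3$-graph $(V,E)$ as a hypergraph with three sides equal to $V$. A box tree in it is \emph{injective} if the $3\cdot6^d$ vertices $x_i(s)$ are distinct. A triple $(A,B,C)$ of disjoint sets with edge density $\alpha$ is \emph{$\eps$-regular} (has $\mathrm{vdisc}_3(\eps)$ in the terminology of \cite{TW}) if
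\[\big||E\cap(A'\times B'\times C')|-\alpha|A'||B'||C'|\big|\leq\eps|A||B||C|\]
for all $A'\subseteq A$, $B'\subseteq B$, $C'\subseteq C$.

\begin{definition}
A hereditary property of $3$-graphs \emph{admits zero $\mathrm{vdisc}_3$-error} if for all $\eps>0$ and $t_0$ there is $T$ with the following property. Each sufficiently large member has an equipartition into $t\in[t_0,T]$ parts in which all triples of distinct parts are $\eps$-regular.
\end{definition}

\subsection{Sufficiency in Theorem \ref{thm:TW}}
If there are no injective box trees of height $d$, then $t(T_d,V^3)=O_d(1/|V|)$. So Proposition \ref{prop:finite} applies to all large members. Use it with a small $\delta$ in place of $\eps$, and with
\[f(N'):=\delta(2p)^{-3},\qquad\text{where }p=p(N'):=2t_0\lceil N'^3/\delta\rceil.\]
Take the common refinement of the three partitions of $V$. Cut each class outside the exceptional parts into as many blocks of size $\lfloor|V|/p\rfloor$ as possible. At most $4\delta|V|$ vertices are left over, and there are between $t_0$ and $2p$ blocks. A product of three blocks has measure at least $(2p)^{-3}$ and lies in an $f(N')$-homogeneous box, so it is $\delta$-homogeneous. Distribute the leftover vertices evenly. All triples of parts are then $O(\delta)$-homogeneous, and hence $O(\delta)$-regular.

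\subsection{Necessity in Theorem \ref{thm:TW}}
The parts found in Proposition \ref{prop:lower} might now coincide. When we cannot make them distinct, we use instead that a union of parts of an equipartition has size divisible by the size of a part.

Suppose that a property admits zero error and contains arbitrarily high injective box trees. We use Section \ref{sec:intervals} with $k=3$ and $m=6$. Let $\lambda:=8/\kappa$. Since $\log_220$ is irrational, there are positive integers $g,h$ with
\[0<\gamma:=\lambda(2^g/20^h-1)<1/12.\]
Put
\[\Lambda:=40\cdot2^g\lambda,\quad\theta:=\min\Big(\theta_0,\frac{\gamma}{10^6\Lambda}\Big),\quad n^*:=\frac{45\Lambda}{\theta^2},\quad\delta:=\frac\gamma{32n^*}.\]
Fix $t_0\geq3\Lambda$ and $\eps>0$ with $2\eps<\min\big(10^{-5},(\kappa\theta^2/60)^3,\delta/(n^*)^2\big)$, and take the corresponding $T$. Let $\cV$ consist of the forks of all windows of length at least $\theta^2/T$. Let $K$ be a large multiple of $T!$ which is suitable for Lemma \ref{lem:words}.

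We consider members whose vertices are the pairs $(j,p)$, with $j\in[3]$ and $p$ a grid interval. We identify this vertex set with $[3]\times[0,1)$, of total measure $3$. Each such member has a partition into $t\in[t_0,T]$ parts of measure $\sigma:=3/t$ for which regularity gives:
\begin{enumerate}[label=(R)]
\item no product of three distinct parts contains both a box in $E^0$ and a box in $E^1$, each of measure greater than $2\eps\sigma^3$.
\end{enumerate}

The first step is the known obstruction from half-graphs \cite{TW}. We include a proof.

\begin{claim}\label{cla:ladder}
There is no such member in which $\{(1,p_1),(2,p_2),(3,p_3)\}$ is an edge exactly when $p_2\leq p_3$.
\end{claim}
\begin{proof}
Call $p$ \emph{good} if, for $j=2,3$, the part containing $(j,p)$ has measure at least $\sigma/100$ on side $j$ both strictly below and strictly above $p$. The other $p$ have total measure at most $4t(\sigma/100+1/K)<1/2$.

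Suppose that for some good $p$ the parts $B\ni(2,p)$ and $B'\ni(3,p)$ differ. Pair the side $2$ vertices of $B$ below $p$ with the side $3$ vertices of $B'$ above $p$, and then exchange ``below'' and ``above''. Otherwise, as $\sigma<1/4$, there are good $p<p'$ and distinct parts $B\ni(2,p),(3,p)$ and $B'\ni(2,p'),(3,p')$. Pair the side $2$ vertices of $B$ below $p$ with the side $3$ vertices of $B'$ above $p'$, and then exchange sides $2$ and $3$.

In both cases we have two rectangles in $B\times B'$ with sides of measure at least $\sigma/100$. With vertices of side $1$, the first forms only edges and the second only non-edges. Some third part has measure at least $(1-2\sigma)/t\geq\sigma/6$ on side $1$. This contradicts (R).
\end{proof}

\begin{claim}\label{cla:meet}
Fix $o\in\Sigma$. There are arbitrarily high injective box trees with the following property. For distinct leaves $s,s',s''$ ending in $o$, and any $i,j,l\in[3]$, the value of $(x_i(s),x_j(s'),x_l(s''))$ depends only on $i,j,l$ and on the three letters that follow $s\wedge s'\wedge s''$ in these leaves.
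\end{claim}
\begin{proof}
Apply Fact \ref{fac:Deuber} as in Lemma \ref{lem:tidy}, now coloring $\varphi$ by the whole labeled $3$-graph on the vertices $x_i(\varphi(s))$, $i\in[3]$, $s\in\Sigma^2$. The resulting tree is still injective. Distinct leaves ending in $o$ separate before their last letter. So if the three letters $a,b,c$ are distinct, the leaves are the images of $ao,bo,co$ under an embedding, and the assertion holds.

Otherwise, by symmetry, the letters are $a,b,b$ with $a\neq b$. Let $c',c''$ be the letters following $s'\wedge s''$. The leaves are the images of $ao,bc',bc''$, so the value depends only on $i,j,l,a,b,c',c''$. Suppose that it is $1$ for $(c',c'')=(c_1,c_2)$ and $0$ for $(c',c'')=(c_3,c_4)$. For $p,q<K$ choose leaves ending in $o$ with
\[s'_p\sqsupseteq b(c_2c_3)^pc_1,\qquad s''_q\sqsupseteq b(c_2c_3)^qc_2c_4.\]
They separate with letters $(c_1,c_2)$ if $p\leq q$, and with $(c_3,c_4)$ if $p>q$. Together with $K$ leaves starting with $a$ and ending in $o$, they contradict Claim \ref{cla:ladder}.
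\end{proof}

Take such a tree and distinct leaves $s(j,p)\sqsupseteq\hat p$ ending in $o$. Consider the member induced on the vertices $(j,p):=x_j(s(j,p))$. Properties (a) and (b) from the proof of Proposition \ref{prop:lower} hold, the latter by Claim \ref{cla:meet}. Take a partition satisfying (R), and apply Lemma \ref{lem:pieces} with $N=t$ to its traces on the three sides. Every piece has measure at least $\theta^2\sigma/3$.

\smallskip\noindent\textbf{Case 1: $|I|\geq\lambda\sigma$.}
Repeat the last three paragraphs of the proof of Proposition \ref{prop:lower}. When selecting $A_j$, ignore the at most two parts already selected. They have measure at most $2\sigma\leq\kappa|I|/4$, so we still find a piece with a $\kappa/20$ fraction of its measure in $v^{(e,j)}$. We obtain three distinct parts whose product contains boxes of both values, with sides of measure at least $\kappa\theta^2\sigma/60$. This contradicts (R).

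\smallskip\noindent\textbf{Case 2: $|I|<\lambda\sigma$.}
Choose a half-open interval $I^*\subseteq[0,1)$ of length $\Lambda\sigma$ containing $x$. By Lemma \ref{lem:pieces}(3), at most $n^*$ pieces meet $I^*$. Hence
\begin{equation}\label{eq:cover}
\text{at most $n^*$ parts cover $[3]\times I^*$ up to measure $\gamma\sigma/16$.}
\end{equation}

\begin{claim}\label{cla:integer}
There is $q\in[1/2,3]$ such that $q|C|/\sigma$ is within $\gamma/8$ of an integer for every cell $C\subseteq I^*$ with $|C|\geq\lambda\sigma$.
\end{claim}
\begin{proof}
The forks $C_2,C_3$ belong to $\cV$. For $e\in\{0,1\}$ put
\[Y_e:=\{2\}\times C_{2+e}^{(e,2)},\qquad Z_e:=\{3\}\times C_{2+e}^{(e,3)}.\]
By Claim \ref{cla:meet}, for each vertex $w$ the value $c_e(w)$ of $(w,y,z)$ is the same for all $y\in Y_e$ and $z\in Z_e$ different from $w$. Let $Q:=\{w:c_0(w)=0,\ c_1(w)=1\}$.

Our labeling gives $\{1\}\times C_1\subseteq Q$. By Claim \ref{cla:meet}, $c_0=c_1$ outside $[3]\times C_3$, so $Q\subseteq[3]\times C_3$. Within this set, $c_0(w)$ and $c_1(w)$ depend only on the side of $w$ and on the labels of the children of $C_2,C_3$ containing it. Therefore $Q$ has measure $q|C|$, with $q\in[1/2,3]$ independent of $C$.

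Let $A$ be any part. The sets $Y_e,Z_e$ have measure at least $\kappa|C|\geq8\sigma$. By \eqref{eq:cover}, there are two further distinct parts having measure at least $\sigma/n^*$ in $Y_e$ and in $Z_e$ respectively. By (R), $c_e$ is constant on $A$ up to measure $\delta\sigma$. So $|A\cap Q|/\sigma$ is within $2\delta$ of $0$ or $1$. Summing over the parts in \eqref{eq:cover}, we find that $|Q|/\sigma$ is within $2\delta n^*+\gamma/16=\gamma/8$ of an integer.
\end{proof}

Next we check that $I^*$ contains a cell of length at least $|I^*|/40$. Let $C$ be the smallest cell of length greater than $|I^*|/2$ containing the midpoint of $I^*$, and let the midpoint lie in $C_n\setminus C_{n-1}$. If $2^{-n}|C|\geq|I^*|/8$, take the cell of this layer containing the midpoint; its length lies between $|I^*|/40$ and $|I^*|/2$. Otherwise choose $1\leq n'<n$ with $2^{-n'}|C|\in[|I^*|/8,|I^*|/4)$. Then $C\setminus C_{n'-1}$ contains the midpoint and has length less than $|I^*|/2$. So it lies in $I^*$, and any of the cells forming $C_{n'}\setminus C_{n'-1}$ will do.

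We thus have a cell in $I^*$ of length $\ell\geq2^g\lambda\sigma$. Every cell contains cells of $1/2$ and of $1/20$ of its length. Choose $l\geq0$ with $2^{-g-l}\ell\in[\lambda\sigma,2\lambda\sigma)$, and take cells $C,C'\subseteq I^*$ of lengths $2^{-g-l}\ell$ and $20^{-h}2^{-l}\ell$. Then $|C'|-|C|\in[\gamma\sigma,2\gamma\sigma)$, so
\[\gamma/2\leq q|C'|/\sigma-q|C|/\sigma<1/2.\]
By Claim \ref{cla:integer} this difference is within $\gamma/4$ of an integer, a contradiction. Theorem \ref{thm:TW} is proved.\qed

\section{Stable regularity without strong stable regularity}\label{sec:sep}

\begin{example}\label{ex:sep}
Let $\cH$ consist of the $3$-partite $3$-hypergraphs of the following form. Each vertex $x$ carries a label $n_x\in\mathbb N$ and a sequence $s_x\in\{0,1\}^{\mathbb N}$. A triple is an edge when exactly two of its vertices have a common label $n$ and the remaining vertex $x$ has $s_x(n)=1$. This family is hereditarily closed.
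\end{example}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
In an ultraproduct of members of $\cH$, let $S$ be the countable set of labels having positive measure on some side. By Fubini, almost no triple has two vertices sharing a label outside $S$. Split the three sides in turn according to the labels in $S$, with one further class for all other labels. On each resulting box the equalities between labels, and any repeated label, are constant almost everywhere. One more split, according to a single bit, gives boxes of depth $0$. So $\cH$ satisfies stable regularity by Theorem \ref{thm:main}.

Suppose that strong stable regularity holds with bound $N$ for $\eps=1/200$ and $f(N')=10^{-8}N'^{-6}$. Let $M:=26N+1$. Take a member of $\cH$ in which, on each side, the label $n\in[M-1]$ has measure $w_n:=1/(n(n+1))$ and the label $M$ has measure $1/M$. Let the bits $s_x(1),\dots,s_x(M)$ be uniform, and independent of one another and of the label.

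Consider partitions as in Definition \ref{def:reg}(3). Let $A$ be a part of largest measure $\alpha$ among all sides, say on the first side. It is not exceptional, $\alpha\geq1/N'$, and each exceptional part has measure at most $\eps\alpha$.

Call $n<M$ \emph{bad} if the average of $(-1)^{s_x(n)}$ over $A$ exceeds $1/2$ in absolute value, or if more than $1/8$ of $A$ has label $n$. By Bessel's inequality fewer than $4/\alpha$ labels are of the first kind. So the number $b$ of bad labels is less than $12/\alpha$. As the $w_n$ decrease, the other labels $n\leq\lceil26/\alpha\rceil$ have total weight at least
\[\frac1{b+1}-\frac1{\lceil26/\alpha\rceil+1}\geq\frac\alpha{13}-\frac\alpha{26}=\frac\alpha{26}.\]
The labels whose class is more than half exceptional on side $2$ or side $3$ have total weight at most $4\eps\alpha=\alpha/50$. Hence some $n\leq26N'$ is not bad and has at least half of its class non-exceptional on both these sides.

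There are then non-exceptional parts $B\subseteq X_2$ and $C\subseteq X_3$, each containing measure at least $w_n/(2N')\geq1/(1404N'^3)$ of vertices with label $n$. For each $e$, at least $1/8$ of $A$ has $n_x\neq n$ and $s_x(n)=e$. So both $E^0$ and $E^1$ have density at least $\frac18(1404N'^3)^{-2}\geq f(N')$ on $A\times B\times C$, a contradiction.
\end{proof}

\section{Ackermann-type lower bounds for stable regularity}\label{sec:ack}

\begin{theorem}\label{thm:ack}
Let $r\geq1$ and let $n$ be sufficiently large in terms of $r$. There is a $3$-partite $3$-hypergraph of rank less than $3r+4$ with no $2^{-3n-12}$-homogeneous partition of size $2^{F_r(n)-6}$.
\end{theorem}

\subsection{The construction}
Put $M:=F_r(n)$. All three sides are $\mathbb F_2^M$, with coordinates $0,\dots,M-1$. We write $x|\ell$ for the first $\ell$ coordinates of $x$.

An integer interval $[s,F_j(s))$ is said to have \emph{order $j$}. For $j\geq1$ it is the union of $s$ consecutive intervals of order $j-1$, its \emph{successors}. Starting from $[n,M)$, of order $r$, we obtain a tree of intervals that ends in singletons.

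Let $I=[s,F_j(s))$ be an interval of order $j\geq1$ in this tree. Let $D_I$ be the set of coordinates below $s$ that are congruent to $j$ modulo $r$. Choose a map $\chi_I$ from $(\mathbb F_2^{D_I})^2$ to the successors of $I$ such that, for every successor $I'$ and all $U,V,W\subseteq\mathbb F_2^{D_I}$,
\begin{equation}\label{eq:qr}
\Big|\mathbb E_{a,b}\,1_U(a)1_V(b)1_W(a+b)\Big(1_{\chi_I(a,b)=I'}-\frac1s\Big)\Big|\leq\frac{s^{-3r}}4.
\end{equation}
A random map works. Indeed, put $Q:=2^{|D_I|}\geq2^{s/r-1}$. By Hoeffding's inequality the probability of failure is at most $2s\,8^Q\exp(-Q^2s^{-6r}/8)$, which is less than $1$ as $s\geq n$ is large.

For $x,y\in\mathbb F_2^M$ put $I_r:=[n,M)$, and let $I_{j-1}$ be the value of $\chi_{I_j}$ on the restrictions of $x,y$ to $D_{I_j}$. Write $I_0=\{\ell(x,y)\}$, and define
\[E:=\{(x,y,z):(x+y+z)|\ell(x,y)=0\}.\]
Only coordinates below $\ell(x,y)$ are read in this process. Hence
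\begin{equation}\label{eq:stop}
\ell(x',y')=\ell(x,y)\quad\text{if $(x',y')$ agrees with $(x,y)$ below $\ell(x,y)$.}
\end{equation}

\begin{lemma}\label{lem:ackrank}
The rank of this hypergraph is less than $3r+4$.
\end{lemma}
\begin{proof}
Suppose that $\rk(B)\geq h+3$ and that $I_j$ is constant on $B$, with least element $s$. Every edge in $B$ satisfies $(x+y+z)|s=0$. So $x|s$, $y|s$ and $z|s$ are all constant on any non-empty box contained in $B\cap E$. Apply Definition \ref{def:rank} three times with $e=1$, taking $i=1,2,3$ in turn. This gives a sub-box of rank at least $h$ on which $x|s$, $y|s$ and $z|s$ are constant. On that sub-box $I_{j-1}$ is constant if $j\geq1$, and the value is constant if $j=0$.

If the rank were at least $3r+4$, doing this for $j=r,\dots,0$ would give a box of rank at least $1$ with constant value. This is impossible.
\end{proof}

\subsection{Analysis of a partition}
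\begin{proof}[Proof of Theorem \ref{thm:ack}]
Let $\theta:=2^{-n-4}$, and consider partitions of the sides into at most $2^{M-6}$ parts each. A \emph{cylinder of level $\ell\in[n,M)$} is a set obtained by fixing $x|\ell$. Call it \emph{$i$-critical} if it contains a fraction between $\theta$ and $1-\theta$ of some part on side $i$.

The $i$-critical cylinders cover at least $7/8$ of side $i$. To see this, let $A$ be a part with at least $4$ elements. If no cylinder contains more than $1-\theta$ of $A$, the critical cylinders of level $n$ miss at most a $2^n\theta=1/16$ fraction of $A$. Otherwise, the smallest such cylinder has level below $M-1$, and the critical ones among its two halves miss at most a $3\theta\leq1/16$ fraction of $A$. The parts with fewer than $4$ elements have total measure at most $1/16$.

Choose $x,y$ uniformly and independently, and put $z:=x+y$. Let $\tau_1,\tau_2,\tau_3$ be the least levels of critical cylinders containing $x,y,z$ on their respective sides, when these exist. For an interval $J$, let $Z_J$ be the event that all three exist and $\min_i\tau_i\in J$. Then $\mathbb P(Z_{[n,M)})\geq5/8$.

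We claim that for $j=r,\dots,0$ there is an interval $J$ of order $j$, with least element $s$, such that
\begin{equation}\label{eq:guess}
\mathbb P(Z_J\text{ and }I_j=J)\geq s^{-3(r-j)-1}.
\end{equation}
This holds for $j=r$. Given $J$ with $j\geq1$, some successor $J'$ has
\[\mathbb P(Z_{J'}\text{ and }I_j=J)\geq s^{-3(r-j)-2}.\]
The event $I_j=J$ depends only on coordinates congruent to $j+1,\dots,r$ modulo $r$, so it does not depend on those in $D_J$. Condition on the coordinates of $x,y$ outside $D_J$. The indicator of $Z_{J'}$ is
\[\prod_i1_{\tau_i\geq\min J'}-\prod_i1_{\tau_i>\max J'},\]
where a factor is $0$ if $\tau_i$ does not exist. Both products have the form appearing in \eqref{eq:qr}. Therefore
\[\mathbb P(Z_{J'}\text{ and }I_{j-1}=J')\geq s^{-3(r-j)-3}-s^{-3r}/2\geq s^{-3(r-j)-4}.\]
Since $\min J'\geq s$, this proves \eqref{eq:guess} for $j-1$.

Taking $j=0$, we find $x,y$ with $\ell:=\ell(x,y)=\min_i\tau_i$. Let $K_1,K_2,K_3$ be the cylinders of level $\ell$ containing $x,y,x+y$. Each $K_i$ contains an $i$-critical cylinder, and at least one $K_i$ is itself $i$-critical. So there are parts $A_1,A_2,A_3$ with $|A_i\cap K_i|\geq\theta|A_i|$ for all $i$, and with $|A_i\setminus K_i|\geq\theta|A_i|$ for some $i$.

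By \eqref{eq:stop}, $K_1\times K_2\times K_3\subseteq E$. Now let $(x',y',z')$ have exactly one entry outside the corresponding $K_i$. Let $p<\ell$ be the first coordinate at which this entry departs from $K_i$. Then $x'+y'+z'$ is non-zero at $p$. Also $\ell(x',y')>p$, since otherwise \eqref{eq:stop} would give $\ell(x,y)=\ell(x',y')\leq p$. So $(x',y',z')\notin E$. Both $E^0$ and $E^1$ therefore have density at least $\theta^3=2^{-3n-12}$ on $A_1\times A_2\times A_3$. With Lemma \ref{lem:ackrank}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
The upper bound is Remark \ref{rem:level}. For the lower bound let $r:=\lfloor(d-4)/3\rfloor\geq3$, and let $n$ be largest with $\eps\leq2^{-3n-12}$. Add $k-3$ one-element sides to the hypergraph from Theorem \ref{thm:ack}. For small $\eps$ this gives
\[N_{k,d}(\eps)\geq F_r(n)\geq F_{r-1}\big(F_2(F_2(n))\big)\geq F_{r-1}(2^{3n+15})\geq F_{r-1}(\lceil1/\eps\rceil).\qedhere\]
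\end{proof}

\begin{thebibliography}{AFKS00}

\bibitem[AFP17]{AFP} N.~Ackerman, C.~Freer and R.~Patel, \emph{Stable regularity for relational structures}, arXiv:1712.09305.

\bibitem[AFKS00]{AFKS} N.~Alon, E.~Fischer, M.~Krivelevich and M.~Szegedy, \emph{Efficient testing of large graphs}, Combinatorica 20 (2000), 451--476.

\bibitem[APS01]{APS} N.~Alon, J.~Pach and J.~Solymosi, \emph{Ramsey-type theorems with forbidden subgraphs}, Combinatorica 21 (2001), 155--170.

\bibitem[CCP21]{CCP} N.~Chavarria, G.~Conant and A.~Pillay, \emph{Continuous stable regularity}, arXiv:2111.05435.

\bibitem[CS21]{CS} A.~Chernikov and S.~Starchenko, \emph{Definable regularity lemmas for NIP hypergraphs}, Q. J. Math. 72 (2021), 1401--1433.

\bibitem[CT24]{CT} A.~Chernikov and H.~Towsner, \emph{Perfect stable regularity lemma and slice-wise stable hypergraphs}, arXiv:2402.07870.

\bibitem[CT25]{CT2} A.~Chernikov and H.~Towsner, \emph{Averages of hypergraphs and higher arity stability}, arXiv:2508.05839.

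\bibitem[CM22a]{CM1} L.~N.~Coregliano and M.~Malliaris, \emph{Countable Ramsey}, arXiv:2203.10396.

\bibitem[CM22b]{CM2} L.~N.~Coregliano and M.~Malliaris, \emph{Weak randomness in graphons and theons}, arXiv:2209.08638.

\bibitem[Deu75]{D} W.~Deuber, \emph{A generalization of Ramsey's theorem for regular trees}, J. Combin. Theory Ser. B 18 (1975), 18--23.

\bibitem[GSW25]{GSW} L.~Gishboliner, A.~Shapira and Y.~Wigderson, \emph{Is it easy to regularize a hypergraph with easy links?}, arXiv:2506.15582.

\bibitem[Gow97]{G} W.~T.~Gowers, \emph{Lower bounds of tower type for Szemer\'edi's uniformity lemma}, Geom. Funct. Anal. 7 (1997), 322--337.

\bibitem[MS14]{MS} M.~Malliaris and S.~Shelah, \emph{Regularity lemmas for stable graphs}, Trans. Amer. Math. Soc. 366 (2014), 1551--1585.

\bibitem[MS19]{MoS} G.~Moshkovitz and A.~Shapira, \emph{A tight bound for hypergraph regularity}, arXiv:1907.07639.

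\bibitem[ST26]{ST} H.~Sheats and C.~Terry, \emph{On the growth of weak regular partitions in $k$-uniform hypergraphs}, arXiv:2611.01203.

\bibitem[Sol12]{S} S.~Solecki, \emph{Abstract approach to Ramsey theory and Ramsey theorems for finite trees}, arXiv:1210.0859.

\bibitem[TW21]{TW} C.~Terry and J.~Wolf, \emph{Irregular triads in $3$-uniform hypergraphs}, arXiv:2111.01737.

\end{thebibliography}
\end{document}
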